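\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bq}{\mathbf q}
\newcommand{\bff}{\mathbf f}
\newcommand{\se}{\mathsf e}
\newcommand{\sg}{\mathsf g}
\newcommand{\sk}{\mathsf k}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\ke}{\mathfrak e}
\newcommand{\betaeff}{\beta_{\mathrm{eff}}}

\title{Two dimensional clock model in the massless phase}
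\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the asymptotics of the spin correlations of the $N$-state clock model with Villain weight, for large $N$ and temperatures well inside the intermediate phase. They are those of the imaginary exponential of a Gaussian free field, so the symmetry $\Z_N$ is enlarged to $U(1)$ at long distances. At the self-dual temperature the two-point exponent is exactly $1/N$. The proof is a renormalisation group analysis that treats electric and magnetic charges together.
\end{abstract}

\tableofcontents

\section{Introduction and Main Results}

The $N$-state clock model is a planar spin system whose spins point in one of $N$ equally spaced directions. Fix an odd integer $L$ and let $\Lambda_M=(\Z/L^M\Z)^2$. With the Villain weight, the model at inverse temperature $\beta>0$ is the probability measure
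\begin{equation}
\mathbb P_{\beta,M}(\theta)\propto\prod_{\{x,y\}\in E(\Lambda_M)}\sum_{m\in\Z}e^{-\frac\beta2(\theta_y-\theta_x+2\pi m)^2},
\qquad \theta_x\in\tfrac{2\pi}{N}\{0,\dots,N-1\}.
\end{equation}
We write $\langle\cdot\rangle_\beta$ for any limit point of these measures as $M\to\infty$. Kramers--Wannier duality relates the model to itself at the inverse temperature
\[
\beta^*=\frac{N^2}{4\pi^2\beta}.
\]

The symmetry group is finite, so the model is ordered at low temperature and disordered at high temperature. Jos\'e, Kadanoff, Kirkpatrick and Nelson \cite{JKKN} and Elitzur, Pearson and Shigemitsu \cite{EPS} predicted a third phase between these two when $N\ge5$; see also \cite{Kad,Car}. In that phase the discreteness of the spins should be invisible at long distances, and one expects
\begin{equation}\label{eq:conj}
\langle e^{i(\theta_x-\theta_y)}\rangle_\beta\sim C|x-y|^{-\frac1{2\pi\betaeff}}
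\end{equation}
for an effective inverse temperature $\betaeff$. The higher correlations should be those of $e^{i\phi}$ for a Gaussian free field $\phi$, which is invariant under all rotations of the spins. Combined with duality, this picture predicts the exponent $1/N$ at the self-dual point $\beta=N/2\pi$.

Fr\"ohlich and Spencer \cite{FS} proved that an intermediate phase with polynomial decay exists when $N$ is large. Their method gives bounds. To our knowledge, neither \eqref{eq:conj} nor the enlargement of the symmetry has been established at any temperature. We prove both.

\begin{theorem}\label{thm:main}
There are constants $L$ and $\beta_0$ with the following property. Suppose that $\min(\beta,\beta^*)\ge\beta_0$. Then there is $\betaeff(\beta)=\beta\big(1+O(e^{-\min(\beta,\beta^*)/10})\big)$ such that, for every integer $1\le k\le\sqrt{\beta/\beta_0}$ and some $c_k>0$,
\begin{equation}\label{eq:main}
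\langle e^{ik(\theta_x-\theta_y)}\rangle_\beta=c_k^2\,|x-y|^{-\frac{k^2}{2\pi\betaeff}}\big(1+O(|x-y|^{-1/2})\big)
\qquad\text{as }|x-y|\to\infty .
\end{equation}
Moreover,
\begin{equation}\label{eq:dualrel}
\betaeff(\beta)\,\betaeff(\beta^*)=\frac{N^2}{4\pi^2}.
\end{equation}
In particular, if $N\ge2\pi\beta_0$ and $\beta=N/2\pi$, the correlation in \eqref{eq:main} is asymptotic to $c_k^2|x-y|^{-k^2/N}$.
\end{theorem}

\begin{theorem}\label{thm:multi}
In the setting of Theorem~\ref{thm:main}, let $y_1,\dots,y_I\in\R^2$ be distinct and let $k_1,\dots,k_I$ be integers with $1\le|k_i|\le\sqrt{\beta/\beta_0}$. Then
\[
\lim_{R\to\infty}R^{\frac{\sum_ik_i^2}{4\pi\betaeff}}\Big\langle\prod_ie^{ik_i\theta_{\lfloor Ry_i\rfloor}}\Big\rangle_\beta
=\mathbf 1_{\sum_ik_i=0}\prod_ic_{|k_i|}\prod_{i<i'}|y_i-y_{i'}|^{\frac{k_ik_{i'}}{2\pi\betaeff}} .
\]
\end{theorem}

The lattice symmetry only forces $\sum_ik_i$ to be a multiple of $N$. The indicator in Theorem~\ref{thm:multi} expresses the emergent $U(1)$ symmetry.

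The theorems cover the interval $\beta_0\le\beta\le N^2/(4\pi^2\beta_0)$, whose endpoints have the predicted orders of magnitude in $N$. They do not reach the two transition points, small values of $N$, or the cosine weight.

\subsection{Related works}

The clock model is equivalent to a gas with two kinds of charges \cite{Kad}. Electric charges encode the discreteness of the spins, and magnetic charges are the vortices. Sharp results are available when only one kind is present. For the Coulomb gas at small activity they are due to Dimock and Hurd \cite{DH} and Falco \cite{Fal1,Fal2}. For the Discrete Gaussian model at high temperature, Bauerschmidt, Park and Rodriguez \cite{BPR1,BPR2} identified the scaling limit, and Park \cite{Park} obtained the fractional charge correlations.

The closest work is that of Park and Wu \cite{PW}. They prove \eqref{eq:conj} for the low temperature Villain model, which is the case $N=\infty$. A recent preprint of OpenAI \cite{OAI} proves Gaussian limits for the Discrete Gaussian model in its whole rough phase, and for the spin fields of the Villain and XY models at low temperature. None of these works treats a model with both kinds of charges.

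\subsection{Overview of the method}

With one kind of charge, the gas is a small bounded perturbation of a Gaussian field. With two kinds this fails. If the electric charges couple to $\phi$ through $e^{i\phi}$, then a pair of vortices couples to $\nabla\phi$ through a real exponential. The sum over all vortex configurations grows fast enough in $\nabla\phi$ to cancel the Gaussian weight.

We therefore do not sum over the charges at the start. The renormalisation group (RG) coordinate is a family of polymer activities, indexed by the charges that are still present. At each scale these charges shift the field, and their own energy at that scale pays for the shift. A neutral cluster is summed over only when it is small at the current scale, as measured by the cost of transporting its charges onto each other. An exact identity then replaces it by a mild local function of the field.

Section~\ref{sec:gas} contains the exact identities. Part I constructs the RG flow, first without and then with observables. Part II derives the theorems from the resulting formula.

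\subsection{Relation to the RG for the Villain model}

Our starting point is the idea of Park and Wu \cite{PW}. They view a spin correlation as a line defect and apply the Cameron--Martin formula to it at every scale. This splits its free energy into quadratic terms and local terms, and the invisibility of closed lines removes the dependence on the line. We apply this procedure to the observable and to every vortex of the model. The line does not appear in the activities, which depend only on its endpoints. No theorem of \cite{PW} is used.

Several other tools are also borrowed. The polymer expansion and the distinction between small and large sets go back to Brydges and Yau \cite{BY}; see \cite{Bry}. We tune the stiffness at the initial scale as in \cite{Bry,Fal1,BPR1}. Assigning each small set to one block, and defining the regulators by a Gaussian recursion, follow Adams, Buchholz, Koteck\'y and M\"uller \cite{ABKM}. Finite range decompositions by polynomials in the Laplacian appear in \cite{Bau}. We prove the versions that we need.

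\subsection{Basic Notations}\label{sec:not}

Let $\Lambda$ be $\Lambda_M$ or $\Z^2$. Functions on oriented sites, edges and faces are $0$-, $1$- and $2$-forms. The pairing $(\cdot,\cdot)$ is bilinear, $|\cdot|$ is the Hermitian $\ell^2$ norm, and $d^*$ is the adjoint of the exterior derivative $d$. The operator $\Delta=dd^*+d^*d$ acts on each component with symbol $\lambda(\xi)=\sum_{i}(2-2\cos\xi_i)\in[0,8]$. We set $\Delta^{-1}=0$ on constants, $P=d\Delta^{-1}d^*$ and $\Pi=1-P$. Edges and faces are located at their lower left vertex. Thus a $1$-form $T$ has a value $T(x)$ with two components, and $\nabla^aT$ denotes its forward differences of order $a$.

\subsubsection{Block structure}

Distances between sets are measured in $\ell^\infty$. For $j\ge1$, the $j$-blocks are the squares of side $L^j$ centred at the points of $L^j\Z^2$. A $j$-polymer $X$ is a finite union of $j$-blocks, and $|X|_j$ is their number. Two blocks are adjacent if they are at distance $1$. A connected polymer is \emph{small} if $|X|_j\le16$ and \emph{large} otherwise. We write $X^+$ for the set of points within distance $L^j/4$ of $X$. For a $j$-block $b$, we write $\square_b$ for the set of points within distance $17L^j$ of $b$. If $X\supset b$ is small and $B\supset b$ is a $(j+1)$-block, then $X^+\subset\square_b\subset B^+$.

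\subsubsection{Choice of parameters}

We choose a small constant $\kappa$, then a large odd $L$, then $A=2^{4L^2}$, and finally a large $\beta_0$. Throughout,
\[
\min(\beta,\beta^*)\ge\beta_0,\qquad\epsilon=e^{-\min(\beta,\beta^*)/10}.
\]
Constants $C,c$ do not depend on $L,N,\beta,j,M$, and $C_L$ may depend on $L$. In the product $C\kappa$, the constant $C$ is also independent of $\kappa$.

\section{Coulomb gas form of the observables}\label{sec:gas}

\subsection{Duality}

For an integer $0$-form $k$ with $\sum_xk_x=0$ and an integer $1$-form $\ell$ on $\Lambda_M$, let
\begin{equation}\label{eq:Z}
Z_\beta(k,\ell)=\sum_\theta\sum_{m\in\Z^{E(\Lambda_M)}}\exp\Big(-\frac\beta2\big|d\theta+2\pi(m+\ell/N)\big|^2+i(k,\theta)\Big).
\end{equation}
The spin correlations are the ratios $Z_\beta(k,0)/Z_\beta(0,0)$, and $\ell$ describes a line defect. A \emph{twist} is one of the $N^2$ closed $1$-forms $\tau$ that take a constant value $\tau_i\in\{0,\dots,N-1\}$ on the edges $(x,x+e_i)$ with $x_i=0$, for $i=1,2$, and vanish elsewhere.

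\begin{lemma}\label{lem:KW}
Identify the sites of $\Lambda_M$ with the faces of the dual torus, and let $d\ell=k$ there. Then $Z_\beta(k,0)$ equals $\sum_\tau Z_{\beta^*}(0,\ell+\tau)$ up to a factor independent of $k$.
\end{lemma}

\begin{proof}
By Poisson summation, the weight of an edge $e$ is proportional to $\sum_{u\in\Z}e^{-u^2/2\beta+iu\,d\theta(e)}$. Summing over $\theta$ leaves the sum of $e^{-|u|^2/2\beta}$ over the integer $1$-forms with $d^*u+k\equiv0$ modulo $N$. Rotating the edges by a right angle turns $u$ into a form on the dual torus with $du\equiv k$. These are the forms $\ell+\tau+dh+Nm$ with $h_x\in\{0,\dots,N-1\}$, each obtained $N$ times. Finally, $|u|^2/\beta=\beta^*|2\pi u/N|^2$.
\end{proof}

\subsection{Covariance decomposition}

\begin{lemma}\label{lem:FRD}
There are polynomials $\rho_j(\lambda)$ of degree at most $L^j/100$, with $\rho_0=1$ and $\rho_j(0)=1$, such that on $[0,8]$
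\[
0\le\rho_{j+1}\le\rho_j\le C(1+L^{2j}\lambda)^{-10},\qquad1-\rho_j\le CL^{2j}\lambda,\qquad1-\rho_1\ge\lambda/8 .
\]
\end{lemma}

\begin{proof}
Write $\lambda=8\sin^2(\vartheta/2)$ and $F_n=\sin^2(n\vartheta/2)/(n^2\sin^2(\vartheta/2))$. This Fej\'er kernel is a polynomial of degree $n-1$ in $\lambda$. It satisfies $0\le F_n\le\min(1,8/(n^2\lambda))$, $1-F_n\le Cn^2\lambda$ and $F_2=1-\lambda/8$. Let $\rho_j$ be the product of $F_n^{10}$ over the powers of two with $2\le n\le L^j/2000$.
\end{proof}

We use the same letters for polynomials in $\lambda$ and the corresponding functions of $\Delta$. These operators commute with $d$ and $d^*$. Set
\[
\chi_j=\rho_{j-1}-\rho_j,\qquad\Gamma_j=\chi_j/\lambda,\qquad\Gamma_{\le j}=(1-\rho_j)/\lambda .
\]
All three are nonnegative and have range at most $L^j/100$, and $\Gamma_1\ge1/8$. Let $\zeta_j$ be a centred Gaussian $0$-form with covariance $\Gamma_j$, so that $d\zeta_j$ has covariance $\chi_jP$. On $\Lambda_M$ we only use $j\le M-1$, so the kernels are those of $\Z^2$. Integrating the bounds of Lemma~\ref{lem:FRD} gives, for $0\le a\le3$,
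\begin{equation}\label{eq:kernel}
\Gamma_j(x,x)\le C\log L,\qquad\E|\nabla^ad\zeta_{j+1}(x)|^2\le CL^{-2j(a+1)},\qquad|\nabla^a\rho_j(x,y)|\le CL^{-j(a+2)} .
\end{equation}
The same lemma gives
\begin{equation}\label{eq:symbol}
\sum_{a=0}^3(L^{2j}\lambda)^a\rho_j\le C,\qquad\sum_{j\ge1}\sum_{a=1}^3(L^{2j}\lambda)^a\rho_j\le C,
\end{equation}
and, for a constant $C_0$ and all large $L$,
\begin{equation}\label{eq:annulus}
\chi_{j+1}(\lambda(\xi))\ge\tfrac12\qquad\text{whenever }C_0\le L^{j+1}|\xi|\le2C_0 .
\end{equation}

\subsection{Electric and magnetic charges}

Let $s\in[-\epsilon,\epsilon]$ be a parameter, to be fixed in Proposition~\ref{prop:bulk}. Put
\[
\beta_s=\frac\beta{1-s},\qquad\se=\frac N{\sqrt{\beta_s}},\qquad\sg=2\pi\sqrt{\beta_s},\qquad\text{so that }\se\sg=2\pi N .
\]
The values of $\se,\sg$ at $s=0$ are $\se_0=2\pi\sqrt{\beta^*}$ and $\sg_0=2\pi\sqrt\beta$. Both are large.

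A \emph{label} is a pair $\bq=(n,q)$ of a finitely supported integer $0$-form and $2$-form. Its charge is $\hat\bq=(\se n,\sg q)$. The observable \eqref{eq:Z} has the external charge
\[
\bff=(\se k/N,\ \sg\,d\ell/N).
\]
For a pair of a real $0$-form $\nu$ and a real $2$-form $v$, define the energy and the shift at scale $j$ by
\[
U_j(\nu,v)=(\nu,\Gamma_j\nu)+(v,\Gamma_jv),\qquad g_j(\nu,v)=i\,d\Gamma_j\nu+d^*\Gamma_jv .
\]
One step of the integration is the operator
\begin{equation}\label{eq:cE}
\cE_j^\bq F(T)=e^{-\frac12U_j(\hat\bq+\bff)+\frac12U_j(\bff)}\,\E F\big(T+d\zeta_j+g_j(\hat\bq+\bff)\big),
\end{equation}
which acts on entire functions of a complex $1$-form $T$.

The remaining scales on $\Lambda_M$ are described as follows. Let $\zeta$ have covariance $\rho_j\Delta^{-1}$. For a $0$-form $\nu$ with zero sum and a $1$-form $\mu$, set
\begin{align}
\cI_j(\nu,\mu;F)&=e^{-\frac12(\nu,\rho_j\Delta^{-1}\nu)-\frac12(\mu,\rho_j\Pi\mu)-i(\nu,\Delta^{-1}d^*\mu)}\,\E F\big(d\zeta+i\,d\rho_j\Delta^{-1}\nu+\rho_j\Pi\mu\big),\label{eq:cI}\\
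\cJ_j(\bq;F)&=\mathbf 1_{\sum_xn_x=0}\sum_{[m]:\,dm=q}\cI_j\big(\se(n+k/N),\ \sg(m+\ell/N);F\big).\label{eq:cJ}
\end{align}
Here $[m]$ runs over integer $1$-forms modulo the forms $dh$ with $h$ integer. The summand is well defined because $\sg(\nu,h)=2\pi(Nn+k,h)\in2\pi\Z$. Note that the phase in \eqref{eq:cI} does not depend on $j$.

Every $F$ to which we apply these operations is entire and has small Gaussian growth. This justifies the complex translations below. The absolute convergence of the sums is checked in Lemma~\ref{lem:cJ}.

\begin{lemma}\label{lem:gas}
Up to a factor independent of $k$ and $\ell$, we have $Z_\beta(k,\ell)=\sum_\bq\cJ_0(\bq;e^{\frac s2(T,T)})$. Moreover,
\begin{equation}\label{eq:CM}
\cJ_{j-1}(\bq;F)=e^{-\frac12U_j(\bff)}\cJ_j(\bq;\cE_j^\bq F).
\end{equation}
\end{lemma}

\begin{proof}
The summand in \eqref{eq:Z} is invariant under $(\theta,m)\mapsto(\theta+2\pi h,m-dh)$. We may therefore sum over $[m]$ and over $\theta\in(\frac{2\pi}N\Z)^{\Lambda_M}$ modulo constants. Apply Poisson summation in $\theta$. The dual lattice consists of the forms $Nn$ with $\sum_xn_x=0$. With $\phi=\sqrt{\beta_s}\,\theta$, $F=e^{\frac s2(T,T)}$ and $\nu,\mu$ as in \eqref{eq:cJ}, each term is proportional to
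\[
\int e^{-\frac12|d\phi+\mu|^2+i(\nu,\phi)}F(d\phi+\mu)\,d\phi .
\]
Translating $\phi$ by $-\Delta^{-1}d^*\mu$ and then by $i\Delta^{-1}\nu$ gives $\cI_0(\nu,\mu;F)$.

For \eqref{eq:CM}, insert $\rho_{j-1}=\rho_j+\Gamma_j\Delta$ in \eqref{eq:cI}. Since $\Delta\Pi=d^*d$, we have $\Gamma_j\Delta\Pi\mu=d^*\Gamma_jd\mu$. It remains to note that $(\nu,d\mu)=\hat\bq+\bff$.
\end{proof}

The next identity removes a neutral cluster of charges from the label.

\begin{lemma}[Absorption]\label{lem:absorb}
Let $p,m$ be integer $1$-forms and let $(\nu,v)=\hat\bq+\bff$. Then $\cJ_j(\bq+(d^*p,dm);F)=\cJ_j(\bq;\tilde F)$, where
\begin{align}
\tilde F(T)&=\exp\Big(i\omega+(i\se p-\sg m,T)-\tfrac12\sg^2(m,\rho_jm)\Big)F(T+\sg\rho_jm),\label{eq:tildeF}\\
\omega&=\se(dp,\Gamma_{\le j}v)-\sg(\nu+\se d^*p,\Gamma_{\le j}d^*m).\label{eq:omega}
\end{align}
\end{lemma}

\begin{proof}
Write $\alpha=\se p$, $\mu'=\sg m$ and $\rho=\rho_j$. It suffices to show that $\cI_j(\nu+d^*\alpha,\mu+\mu';F)=\cI_j(\nu,\mu;\tilde F)$ for each $\mu$ in \eqref{eq:cJ}. Let $u=i\alpha-\mu'$ and $S=i\,d\rho\Delta^{-1}\nu+\rho\Pi\mu$. The Cameron--Martin formula gives
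\[
\E\,e^{(u,d\zeta+S)}F(d\zeta+S+\rho\mu')=e^{(u,S)+\frac12(u,\rho Pu)}\,\E F(d\zeta+S+\rho Pu+\rho\mu').
\]
Since $\rho Pu+\rho\mu'=i\,d\rho\Delta^{-1}d^*\alpha+\rho\Pi\mu'$, the arguments of $F$ on the two sides agree. The real part of $(u,S)+\frac12(u,\rho Pu)-\frac12(\mu',\rho\mu')$ is
\[
-(d^*\alpha,\rho\Delta^{-1}\nu)-\tfrac12(d^*\alpha,\rho\Delta^{-1}d^*\alpha)-(\mu',\rho\Pi\mu)-\tfrac12(\mu',\rho\Pi\mu'),
\]
so the moduli of the prefactors agree. Its imaginary part is $(\alpha,\rho\Pi\mu)-(\nu+d^*\alpha,\rho\Delta^{-1}d^*\mu')$. The phases therefore agree provided that, modulo $2\pi$,
\[
\omega\equiv-(\alpha,P\mu)-(\alpha,\rho\Pi\mu)-(\nu+d^*\alpha,\Gamma_{\le j}d^*\mu').
\]
The first two terms add up to $-(\alpha,\mu)+(d\alpha,\Gamma_{\le j}d\mu)$. Finally $(\alpha,\mu)\in2\pi\Z$, because $\se\sg=2\pi N$ and $N\mu/\sg$ is integer valued.
\end{proof}

The last step is the reason why the line $\ell$ enters \eqref{eq:cE} and \eqref{eq:tildeF} only through its endpoints $d\ell$.

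\section*{Part I. Renormalisation Group Analysis}
\addcontentsline{toc}{section}{Part I. Renormalisation Group Analysis}

\section{RG coordinate spaces}

\subsection{Regulators}

For a finite set $S$, let
\[
W_j(S,T)=\sum_{a=0}^3L^{2ja}\sum_{x\in S}|\nabla^aT(x)|^2,
\]
and let $W_j'$ be the same sum without the term $a=0$. If $S$ is a square of side between $L^j$ and $40L^j$, the discrete Sobolev inequality gives
\begin{equation}\label{eq:sob}
L^j\sup_S|T|+L^{2j}\sup_S|\nabla T|\le CW_j(S,T)^{1/2}.
\end{equation}
For a nonnegative Hermitian form $Q$, define
\[
\cS_jQ(T)=\sup_{\eta\in\ell^2}\Big(Q(T+\chi_j^{1/2}\eta)-\tfrac16|\eta|^2\Big).
\]
The regulator of a $j$-polymer is $G_j(X,T)=\exp(\frac12Q_j(X^+,T))$, where
\[
Q_1(S,\cdot)=\kappa W_1(S,\cdot),\qquad Q_{j+1}(S,\cdot)=\cS_{j+1}Q_j(S,\cdot)+\kappa W_{j+1}'(S,\cdot).
\]

\begin{lemma}\label{lem:reg}
The form $Q_j(S,\cdot)$ increases with $S$ and is additive over sets at distance at least $L^j/2$. Moreover,
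\[
\kappa W_j(S,\cdot)\le Q_j(S,\cdot)\le\cS_{j+1}Q_j(S,\cdot)\le C\kappa W_j(S,\cdot).
\]
\end{lemma}

\begin{proof}
Monotonicity is clear. If $Q$ depends on $T$ only in a set $S'$, then $\cS_iQ$ depends on $\chi_i$ only through its restriction to $S'\times S'$. For $i\le j$ this matrix is block diagonal over sets at distance more than $L^j/100$, which gives additivity.

Let $W_1''=W_1$ and $W_i''=W_i'$ for $i\ge2$. Unfolding the recursion,
\[
\cS_{j+1}Q_j(S,T)=\sup_{\eta_2,\dots,\eta_{j+1}}\Big(\kappa\sum_{i=1}^jW_i''(S,T+\psi_i)-\frac16\sum_l|\eta_l|^2\Big),\qquad\psi_i=\sum_{l=i+1}^{j+1}\chi_l^{1/2}\eta_l .
\]
The choice $\eta=0$ in the recursion gives the lower bounds. For the upper bound, use $W''_i(T+\psi)\le2W''_i(T)+2W''_i(\psi)$ and $\sum_{i\le j}W_i''\le CW_j$. By Cauchy--Schwarz, $|\hat\psi_i(\xi)|^2\le\rho_i\sum_l|\hat\eta_l(\xi)|^2$. Hence $\sum_iW_i''(\Lambda,\psi_i)\le C\sum_l|\eta_l|^2$ by \eqref{eq:symbol}. For small $\kappa$ this is dominated by the negative term.
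\end{proof}

\subsection{Weights of labels}

Define
\[
\|\bq\|_j=\min_{p,m}\Big(\se_0\|n-d^*p\|_1+\sg_0\|q-dm\|_1+L^{-j}\big(\se_0\|p\|_1+\sg_0\|m\|_1\big)\Big),
\]
where $p,m$ are integer $1$-forms, and let $w_j(\bq)=(1+\|\bq\|_j)^4$. Then
\begin{equation}\label{eq:w}
w_{j+1}\le w_j,\qquad w_j(\bq+\bq')\le w_j(\bq)w_j(\bq').
\end{equation}

Now let $X$ be small, let $b\subset X$ be a block, and let $\bq$ be supported in $X^+$. The total charge of $\bq$ is $u(\bq)=\se_0|\sum n|+\sg_0|\sum q|$. Its transport cost is
\[
t(\bq)=\min_{p,m}L^{-j}\big(\se_0\|p\|_1+\sg_0\|m\|_1\big).
\]
Here $p,m$ are integer forms on the edges with both endpoints in $\square_b$, such that $n-d^*p$ is supported on the centre of $b$ and $q-dm$ on a fixed face next to it. If $u(\bq)=0$, these conditions say that $\bq=(d^*p,dm)$.

\begin{lemma}\label{lem:transport}
We have $\|\bq\|_{j+1}\le u(\bq)+t(\bq)/L$ and $t(\bq)\le C\|\bq\|_j$.
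\end{lemma}

\begin{proof}
The first bound is immediate. For the second, take a minimiser $(p,m)$ in $\|\bq\|_j$. Push the flow $p$ forward by a coordinatewise $1$-Lipschitz retraction of $\Lambda$ onto $\square_b$. This fixes $n$ and increases neither $\|p\|_1$ nor $\|n-d^*p\|_1$. Then carry each unit of $n-d^*p$ to the centre along at most $CL^j$ edges. Treat $m$ in the same way on the dual lattice.
\end{proof}

\subsection{Normed spaces}

An \emph{activity} at scale $j$ assigns to each connected $j$-polymer $X$, and each label $\bq$ supported in $X^+$, an entire function $K(X,\bq,T)$ of $T|_{X^+}$. For a general polymer we set $K(X,\bq)=\prod_YK(Y,\bq|_{Y^+})$, where $Y$ runs over the components of $X$. This is taken to be $0$ if $\bq$ is not supported in $X^+$. In particular $K(\emptyset,\bq)=\mathbf 1_{\bq=0}$. Sums of activities are formed on connected polymers. The norm is
\[
[K(X)]_j=\sum_\bq w_j(\bq)\sup_T\frac{|K(X,\bq,T)|}{G_j(X,T)},\qquad\|K\|_j=\sup_{X\text{ connected}}A^{|X|_j}[K(X)]_j .
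\]
The marginal activity $V_s$ vanishes unless $\bq=0$ and $X$ is a single block $b$, in which case
\[
V_s(b,T)=\frac s4\sum_{x\in b}\sum_{e\ni x}T_e^2 .
\]
By Lemma~\ref{lem:reg}, $\|V_s\|_j\le CA|s|$.

There are three symmetries. The first consists of the lattice isometries that preserve the blocks. The second is the change of sign of $\bq$, $T$ and $\bff$. The third is complex conjugation of $K$ and $T$, combined with a change of sign of the electric parts of $\bq$ and $\bff$. When $\bff=0$, we call $K$ \emph{symmetric} if it is invariant under all three.

\subsection{Gaussian estimates}

We say that the step from $j$ to $j+1$ has \emph{loss} $\Xi\ge1$ if the following holds. For each nonempty $j$-polymer $X$ there is an external charge $\bff'$ that agrees with $\bff$ within distance $L^{j+1}/10$ of $X^+$ and satisfies
\begin{equation}\label{eq:loss}
e^{3U_{j+1}(\bff')}\le\Xi\,2^{|X|_j}.
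\end{equation}
For $\bff=0$ we take $\Xi=1$.

\begin{lemma}\label{lem:int}
Let $\bq$ be supported in $X^+$, let $F$ depend on $T|_{X^+}$, and suppose that $|F|\le G_j(X,\cdot)$. Then
\[
|\cE_{j+1}^\bq F(T)|\le\Xi\,4^{|X|_j}e^{-\frac14U_{j+1}(\hat\bq)}\exp\Big(\tfrac12\cS_{j+1}Q_j(X^+,T)\Big).
\]
\end{lemma}

\begin{proof}
By the finite range property we may replace $\bff$ by $\bff'$. Abbreviate $Q=Q_j(X^+,\cdot)$ and drop the index $j+1$. Lemma~\ref{lem:reg} and \eqref{eq:symbol} give $Q(\chi^{1/2}\eta)\le\frac12|\eta|^2$. The covariance of $d\zeta$ is at most $\chi$. Completing the square and using $(1-x)^{-1/2}\le e^x$ on $[0,\frac12]$, we obtain
\[
\E e^{\frac12Q(T+d\zeta)}\le e^{\E Q(d\zeta)}\sup_\eta e^{\frac12(Q(T+\chi^{1/2}\eta)-|\eta|^2)}.
\]
By \eqref{eq:kernel}, $\E Q(d\zeta)\le C\kappa|X|_j\le|X|_j\log2$.

Next, $g(\hat\bq)=\chi^{1/2}\eta_1$ and $g(\bff')=\chi^{1/2}\eta_2$ with $|\eta_1|^2\le U(\hat\bq)$ and $|\eta_2|^2\le U(\bff')$. By Cauchy--Schwarz,
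\[
Q\big(T+\chi^{1/2}(\eta+\eta_1+\eta_2)\big)\le\cS Q(T)+\tfrac16|\eta+\eta_1+\eta_2|^2\le\cS Q(T)+|\eta|^2+\tfrac14|\eta_1|^2+|\eta_2|^2 .
\]
The exponent of the prefactor in \eqref{eq:cE} is at most $-\frac38U(\hat\bq)+2U(\bff')$. Combine these bounds with \eqref{eq:loss}.
\end{proof}

\begin{lemma}\label{lem:cJ}
On $\Lambda_M$, if $|F|\le G_j(\Lambda_M,\cdot)$, then the sum \eqref{eq:cJ} converges absolutely and $|\cJ_j(\bq;F)|\le\exp(CL^{2(M-j)})$ for all $\bq$.
\end{lemma}

\begin{proof}
Let $U=(\nu,\rho_j\Delta^{-1}\nu)+(\mu,\rho_j\Pi\mu)$, and let $S$ be the shift in \eqref{eq:cI}. By \eqref{eq:symbol}, $W_j(\Lambda_M,S)\le CU$. Diagonalising in Fourier space gives $\E e^{C\kappa W_j(\Lambda_M,d\zeta)}\le\exp(CL^{2(M-j)})$. So Lemma~\ref{lem:reg} yields $|\cI_j|\le\exp(CL^{2(M-j)}-U/4)$.

We have $U\ge|h|^2$, where $h$ is the projection of $\mu$ onto the constant $1$-forms. As $[m]$ runs over the classes with $dm=q$, the vector $h$ runs once over a translate of $\sg\Z^2$, in orthonormal coordinates. The sum of $e^{-|h|^2/4}$ is thus at most $C$.
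\end{proof}

\section{RG map}

\subsection{Definition of the RG map}

A \emph{rooted} $j$-polymer is a $j$-polymer $X$ with a chosen block, the root, in each small component $Y$. Its weight is $\varpi(X)=\prod_{Y\text{ small}}|Y|_j^{-1}$, so the weights of the rootings of a polymer add up to $1$. Its image $\bar X$ is the union of the $(j+1)$-blocks that contain a root or meet a large component. Note that $X^+\subset\bar X^+$.

Let $X$ be small with root $b$, and let $F_{X,\bq}=\cE_{j+1}^\bq K(X,\bq)$. We call $\bq$ \emph{absorbable} if $u(\bq)=0$ and $t(\bq)\le L$. There are finitely many such labels, and they do not depend on $s$. For an absorbable label, define $\tilde F_{X,b,\bq}$ by \eqref{eq:tildeF}--\eqref{eq:omega} at scale $j+1$, with $F=F_{X,\bq}$ and $(\nu,v)=\bff$, averaged uniformly over all minimisers $(p,m)$ in $t(\bq)$. Put
\[
\Phi_b=\sum_{X\supset b\text{ small}}\ \sum_{\bq\text{ absorbable}}|X|_j^{-1}\tilde F_{X,b,\bq},\qquad\delta_B=-\sum_{b\subset B}\Phi_b(0),
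\]
where $B$ is a $(j+1)$-block.

\begin{definition}\label{def:RG}
For a $(j+1)$-polymer $Y$, let
\begin{equation}\label{eq:Kprime}
K'(Y,\bq)=\sum_{X,D:\ \bar X\cup D=Y}\varpi(X)\Big(\prod_{B\subset D}\delta_B\Big)\cE_{j+1}^\bq K(X,\bq),
\end{equation}
where $X$ is a rooted $j$-polymer and $D$ is a $(j+1)$-polymer. The activity $K_+$ agrees with $K'$ on connected polymers, except for one change on single blocks $B$. For each small $X$ with root $b\subset B$ and each absorbable $\bq$, we remove the term $|X|_j^{-1}F_{X,\bq}$ from $K'(B,\bq)$ and add $|X|_j^{-1}\tilde F_{X,b,\bq}$ to $K'(B,0)$.
\end{definition}

On $\Lambda_M$, write $Z_j(K)=\sum_X\sum_\bq\cJ_j(\bq;K(X,\bq))$, the first sum being over all $j$-polymers.

\begin{proposition}\label{prop:alg}
Let $\|K\|_j<\infty$. On $\Lambda_M$, for $j\le M-2$,
\begin{equation}\label{eq:step}
Z_{j+1}(K_+)=e^{\frac12U_{j+1}(\bff)}\prod_B(1+\delta_B)\,Z_j(K).
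\end{equation}
The map $K\mapsto K_+$ commutes with the three symmetries. If each $K(X)$ depends on $\bff$ only within distance $L^j$ of $X$, then $K_+(Y)$ and $\delta_B$ depend on $\bff$ only within distance $L^{j+1}$ of $Y$ and $B$.
\end{proposition}

\begin{proof}
Let $Y_1,Y_2$ be $(j+1)$-polymers at distance greater than $1$. The image of a connected polymer is connected. Hence the pairs $(X,D)$ in \eqref{eq:Kprime} for $Y_1\cup Y_2$ are exactly the unions of pairs for $Y_1$ and for $Y_2$. The sets $Y_1^+,Y_2^+$ are more than $L^{j+1}/2$ apart. So their fluctuation fields are independent, the labels in one do not shift the field in the other, and the prefactor in \eqref{eq:cE} factorises. Thus $K'$ is multiplicative over components. Summing \eqref{eq:Kprime} over $Y$ and using \eqref{eq:CM} gives \eqref{eq:step} with $K'$ in place of $K_+$.

To pass to $K_+$, apply Lemma~\ref{lem:absorb} to one single-block component $B$ at a time. The forms $p,m$ are supported in $B^+$. The labels and fields of the other components lie beyond the range of $\rho_{j+1}$ and $\Gamma_{\le j+1}$ from there. They therefore do not contribute to \eqref{eq:omega} and do not feel the shift $\sg\rho_{j+1}m$. The last two assertions follow from the formulas and the finite range property.
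\end{proof}

The formulas for $K_+$ are local. They make sense on $\Z^2$, and for external charges whose sum is not zero.

\subsection{Contraction estimates on small sets}

In this subsection $X$ is small with root $b\subset B$, and
\[
\sk=\Xi\sup_T|K(X,\bq,T)|/G_j(X,T).
\]

\begin{lemma}\label{lem:nonabs}
If $\bq$ is not absorbable, then $w_{j+1}(\bq)|F_{X,\bq}|\le CL^{-4}w_j(\bq)\,\sk\,G_{j+1}(B,\cdot)$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:int} gives $|F_{X,\bq}|\le C\sk\,e^{-U_{j+1}(\hat\bq)/4}G_{j+1}(B,\cdot)$. Write $u=u(\bq)$ and $t=t(\bq)$, and let $c_1$ be a small constant.

Suppose first that $u=0$ and $t>L$, or that $u>0$ and $t\ge c_1Lu$. In the latter case $u\ge1$. By Lemma~\ref{lem:transport}, $1+\|\bq\|_{j+1}\le Ct/L\le C\|\bq\|_j/L$. Hence $w_{j+1}(\bq)\le CL^{-4}w_j(\bq)$.

In the remaining case $u\ge2\pi\sqrt{\beta_0}$ and $t<c_1Lu$. For $\xi$ in the annulus of \eqref{eq:annulus}, the Fourier transforms satisfy
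\[
\se|\hat n(\xi)|+\sg|\hat q(\xi)|\ge u/2-C|\xi|L^jt\ge u/4,
\]
if $c_1$ is small enough. Integrating over the annulus gives $U_{j+1}(\hat\bq)\ge cu^2\ge16\log L$, by the choice of $\beta_0$. Now use $w_{j+1}\le w_j$.
\end{proof}

For absorbable labels we compare the two seminorms
\[
|T|_b=W_j(\square_b,T)^{1/2},\qquad r=W_{j+1}(B^+,T)^{1/2}.
\]
Let $\bar T$ be the constant $1$-form that equals $T$ at the centre of $b$. Then
\begin{equation}\label{eq:scaling}
|T|_b\le Cr/L,\qquad|T-\bar T|_b\le Cr/L^2 .
\end{equation}
Indeed, the terms of $W_j$ with $a=0,1$ are bounded by \eqref{eq:sob} on $B^+$, and those with $a\ge2$ are at most $L^{-4}r^2$.

\begin{lemma}\label{lem:abs}
Let $\bq$ be absorbable and $\tilde F=\tilde F_{X,b,\bq}$. Then
\[
|\tilde F(0)|\le C\sk,\qquad|D^2\tilde F(0)(T,T')|\le Cw_j(\bq)\,\sk\,|T|_b|T'|_b .
\]
For $a\in\{1,3\}$, the difference between $\tilde F$ and its Taylor polynomial of degree $a-1$ at $0$ is at most $CL^{-a}w_j(\bq)\,\sk\,G_{j+1}(B,\cdot)$ in modulus.
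\end{lemma}

\begin{proof}
Let $t=t(\bq)\le L$. By \eqref{eq:sob}, $|(i\se p-\sg m,T)|\le Ct|T|_b$. By \eqref{eq:kernel}, $|\sg\rho_{j+1}m|_b\le C$. Also $\omega$ is real and $(m,\rho_{j+1}m)\ge0$. Lemmas~\ref{lem:reg} and \ref{lem:int} therefore give
\begin{equation}\label{eq:growth}
|\tilde F(T)|\le C\sk\exp\big(Ct|T|_b+C\kappa|T|_b^2\big).
\end{equation}
Put $z=(1+t)|T|_b$. On the set $\{z\le1\}$ we have $|\tilde F|\le C\sk$. By Cauchy's inequality, the homogeneous Taylor term of degree $l$ is at most $C\sk z^l$. This gives the first two bounds, by polarisation and $(1+t)^4\le Cw_j(\bq)$.

If $z\le\frac12$, the Taylor remainder is at most $C\sk z^a$. If $z>\frac12$, we bound $\tilde F$ and its Taylor polynomial separately. In both cases the remainder is at most $C\sk z^a\exp(Cz+C\kappa|T|_b^2)$. By \eqref{eq:scaling}, $z\le C(1+t)r/L\le Cr$, and $C\kappa|T|_b^2\le\kappa r^2/4$ for large $L$. The remainder is thus at most
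\[
C\sk\Big(\frac{1+t}L\Big)^ar^ae^{Cr+\kappa r^2/4}\le CL^{-a}w_j(\bq)\,\sk\,e^{\kappa r^2/2}.
\]
Finally $e^{\kappa r^2/2}\le G_{j+1}(B,T)$ by Lemma~\ref{lem:reg}.
\end{proof}

\subsection{Estimate on the full RG map}

Let $\cL K$ be the part of $K_+$ that comes from the terms of \eqref{eq:Kprime} in which either $X$ is small and $D=\emptyset$, or $X=\emptyset$ and $D$ is one block. It is linear in $K$ and supported on single blocks. Its label-zero part is $\sum_{b\subset B}(\Phi_b-\Phi_b(0))$, and its other labels are the non-absorbable ones. If $\bff=0$, then $\cL V_s=V_s$.

\begin{proposition}\label{prop:step}
Suppose that $A^2\Xi\|K\|_j\le1$. Then $|\delta_B|\le\Xi\|K\|_j$, and the following hold.
\begin{enumerate}
\item[(i)] With $\|K\|_j^{\rm large}$ denoting the norm restricted to large polymers,
\[
\|K_+-\cL K\|_{j+1}\le\Xi L^{-1}\|K\|_j^{\rm large}+A^4\Xi^3\|K\|_j^2 .
\]
\item[(ii)] $[\cL K(B)]_{j+1}\le C\Xi L^{-1}\sum_X[K(X)]_j$, where $X$ runs over the small sets that meet $B$.
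\item[(iii)] If $\bff=0$ and $K$ is symmetric, there is a real number $s[K]$ with $|s[K]|\le\|K\|_j$ and
\[
\|\cL K-V_{s[K]}\|_{j+1}\le CL^{-1}\|K\|_j .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
At most $CL^2$ small sets meet $B$, and each has $[K(X)]_j\le A^{-1}\|K\|_j$. Lemma~\ref{lem:abs} gives $|\delta_B|\le CL^2A^{-1}\Xi\|K\|_j\le\Xi\|K\|_j$. Part (ii) follows from Lemma~\ref{lem:nonabs} and Lemma~\ref{lem:abs} with $a=1$.

For (i), let $X$ be large and connected. A tour of a spanning tree lists its blocks in fewer than $2|X|_j$ steps, and any $L$ consecutive blocks of the list meet at most four $(j+1)$-blocks. Hence $|\bar X|_{j+1}\le4+8|X|_j/L\le|X|_j/2$.

For a general term of \eqref{eq:Kprime}, let $l$ be the number of components of $X$ plus $|D|_{j+1}$, and let $y=|Y|_{j+1}$. The preceding bound gives $|X|_j\ge2(y-l)$. By \eqref{eq:w} and Lemmas~\ref{lem:reg} and \ref{lem:int}, the term contributes to $[K'(Y)]_{j+1}$ at most $\varpi(X)$ times
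\[
\Xi\,(4/A)^{|X|_j}(\Xi\|K\|_j)^l\le\Xi\,(4/A)^{2y}(A^2\Xi\|K\|_j)^l .
\]
If $X$ is large and connected and $D=\emptyset$, we have instead the bound $\Xi(4/A)^{2y}\|K\|_j^{\rm large}$. All other terms of $K_+-\cL K$ have $l\ge2$. There are at most $2^{(3L^2+1)y}$ pairs $(X,D)$, disregarding roots, because $X\subset Y^+$ and $D\subset Y$. Since $A\cdot2^{3L^2+1}(4/A)^2\le L^{-1}$, part (i) follows.

For (iii), the symmetries make $\Phi_b$ even and real on real forms. The restriction of $D^2\Phi_b(0)$ to constant forms is invariant under the symmetries of the square. It therefore equals $2V_{s[K]}(b,\cdot)$ for a real number $s[K]$, which does not depend on $b$. By Lemma~\ref{lem:abs}, $|s[K]|\le CA^{-1}\|K\|_j$.

The quadratic forms $\frac12D^2\Phi_b(0)$ and $V_{s[K]}(b,\cdot)$ are bounded by $CA^{-1}\|K\|_j|T|_b^2$, and they agree at $\bar T$. By \eqref{eq:scaling} they differ at $T$ by at most $CA^{-1}\|K\|_jL^{-3}r^2$. Together with Lemma~\ref{lem:abs} for $a=3$, this gives
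\[
|\Phi_b-\Phi_b(0)-V_{s[K]}(b)|\le CA^{-1}L^{-3}\|K\|_jG_{j+1}(B,\cdot).
\]
Sum over the $L^2$ blocks $b\subset B$, and bound the non-absorbable labels by Lemma~\ref{lem:nonabs}.
\end{proof}

\section{Bulk RG flow}

\subsection{Initialisation}

For a $1$-block $b$, let $\tilde V(b,T)=V_s(b,T)-\E V_s(b,d\zeta_1)$. Let $X(\bq)$ be the union of the $1$-blocks that contain a site with $n\ne0$ or a vertex of a face with $q\ne0$. Define
\begin{equation}\label{eq:K1}
K_1(X,\bq)=\sum_{X':\ X'\cup X(\bq)=X}\cE_1^\bq\prod_{b\subset X'}\big(e^{\tilde V(b)}-1\big).
\end{equation}
This is multiplicative over components, by the finite range property. It depends on $\bff$ only within distance $L$ of $X$, and it respects the three symmetries. Since $\sum_bV_s(b,T)=\frac s2(T,T)$, Lemma~\ref{lem:gas} gives
\begin{equation}\label{eq:Z1}
Z_\beta(k,\ell)=\mathrm{const}\cdot e^{-\frac12U_1(\bff)}Z_1(K_1),
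\end{equation}
with a constant independent of $k$ and $\ell$.

\begin{lemma}\label{lem:init}
Suppose that $\bff$ consists of point charges of modulus at most $2\beta_0^{-1/2}$, at mutual distances at least $10L$. Then $\|K_1\|_1\le C_L\epsilon$. If $\bff=0$, then $\|K_1-V_s\|_1\le C_L\epsilon^2$.
\end{lemma}

\begin{proof}
Let $E_b=\frac12\sum_{x\in b}\sum_{e\ni x}|T_e|^2$. Since $|s|\le\epsilon$,
\begin{equation}\label{eq:expV}
|e^{\tilde V(b)}-1|\le C_L\epsilon\,e^{\kappa E_b/4},\qquad|e^{\tilde V(b)}-1-\tilde V(b)|\le C_L\epsilon^2e^{\kappa E_b/4}.
\end{equation}
Repeat the proof of Lemma~\ref{lem:int} with $Q(T)=\frac\kappa2\sum_{x\in X^+}|T(x)|^2$. Now $\cS_1Q\le Q_1(X^+,\cdot)$, while $\E Q(d\zeta_1)$ and $U_1(\bff')$ are at most $C_L|X|_1$. Each term of \eqref{eq:K1} is therefore bounded by
\[
C_L^{|X|_1}\epsilon^{|X'|_1}e^{-\frac14U_1(\hat\bq)}G_1(X,\cdot).
\]
We have $U_1(\hat\bq)\ge\frac18(\se^2|n|^2+\sg^2|q|^2)$. Also, $w_1(\bq)$ is at most the product of the factors $(1+\se_0|n_x|)^4$ and $(1+\sg_0|q_f|)^4$ over the sites and faces. Since $\se^2\ge39\beta^*$ and $\sg^2\ge39\beta$, the sum over the nonzero values on one site or face contributes at most $\epsilon^8$. A site or face touches at most four blocks. Hence
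\[
\sum_{\bq:\,X(\bq)=X''}w_1(\bq)e^{-\frac14U_1(\hat\bq)}\le(C_L\epsilon^2)^{|X''|_1}.
\]
It follows that $[K_1(X)]_1\le(C_L\epsilon)^{|X|_1}$, and that on a single block the nonzero labels contribute at most $C_L\epsilon^2$. If $\bff=0$, then $\cE_1^0\tilde V(b)=V_s(b)$, and the second bound in \eqref{eq:expV} completes the proof.
\end{proof}

\subsection{Choice of the effective temperature}

The bulk flow is the sequence $K_{j+1}=(K_j)_+$ on $\Z^2$ with $\bff=0$, started from \eqref{eq:K1}.

\begin{proposition}\label{prop:bulk}
There is $s\in[-\epsilon,\epsilon]$ for which the bulk flow satisfies $\|K_j\|_j\le C_L\epsilon L^{-j/2}$ for all $j\ge1$.
\end{proposition}

\begin{proof}
Let $\mathcal K$ be the set of real sequences $(s_j)_{j\ge1}$ with $|s_j|\le\epsilon L^{-(j-1)/2}$. It is convex, and compact in the product topology. Given such a sequence, take $s=s_1$ and define symmetric activities by
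\[
H_1=K_1-V_{s_1},\qquad H_{j+1}=(V_{s_j}+H_j)_+-V_{s_j+s[H_j]} .
\]
The activity $V_{s_j}$ vanishes on large sets and is fixed by $\cL$. So parts (i) and (iii) of Proposition~\ref{prop:step} give
\[
\|H_{j+1}\|_{j+1}\le CL^{-1}\|H_j\|_j+C_L(|s_j|+\|H_j\|_j)^2 .
\]
By Lemma~\ref{lem:init} and induction, $\|H_j\|_j\le\epsilon^{3/2}L^{-(j-1)/2}$ when $L$ and then $\beta_0$ are large. Consequently
\[
s_j'=-\sum_{i\ge j}s[H_i]
\]
defines a map from $\mathcal K$ to itself.

This map is continuous. Indeed, for fixed $Y$ and $\bq$, the function $H_{j+1}(Y,\bq,T)$ is built from finitely many functions $H_j(X,\bq',\cdot)$ and $V_{s_j}(b,\cdot)$ by products, shifts, exponential factors and Gaussian integrals. The shifts and factors are continuous in $s$, and the Gaussian measures do not depend on $s$. The integrands are dominated, locally uniformly in $T$, by a multiple of $e^{C\kappa W_j(Y^+,d\zeta_{j+1})}$, which is integrable. By induction, $H_j(X,\bq,T)$ is jointly continuous in the sequence and in $T$. Cauchy's formula shows that $s[H_j]$ is continuous, and the series for $s_j'$ converges uniformly.

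The Schauder--Tychonoff theorem provides a fixed point. It satisfies $s_{j+1}=s_j+s[H_j]$, so $V_{s_j}+H_j$ is the bulk flow.
\end{proof}

From now on $s$ is fixed by Proposition~\ref{prop:bulk}, and we set $\betaeff=\beta_s$.

\section{Observable RG flow}

\begin{assumption}\label{ass}
The external charge is $\bff=\sum_{i=1}^I\bff_i$, where $\bff_i$ is a charge of modulus at most $2\beta_0^{-1/2}$ on one site or face $x_i$. If $I\ge2$, the total electric and total magnetic charges vanish, and the distances between the $x_i$ lie in $[R,\varrho R]$, with $R$ sufficiently large depending on $I$ and $\varrho$.
\end{assumption}

Let $K_j^\bff$ and $\delta_B^\bff$ denote the flow started from \eqref{eq:K1} with external charge $\bff$. It lives on $\Z^2$, or on $\Lambda_M$ with $M$ large and $j\le M-1$. Constants $C'$ may depend on $I$, $\varrho$ and $L$, but not on $R$, $j$ or $M$.

\begin{proposition}\label{prop:obs}
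Under Assumption~\ref{ass}, for all $j$ and all $j$-blocks $B$,
\[
\|K_j^\bff\|_j\le C'L^{-j/2},\qquad|\delta_B^\bff|\le\min\big(\tfrac12,\,C'L^{-j/2}\big).
\]
\end{proposition}

\begin{proof}
Let $a_j=\|K_j^\bff\|_j$, and let $\epsilon_j=C_L\epsilon L^{-j/2}$ be the bound of Proposition~\ref{prop:bulk}. Call a $j$-polymer \emph{near} if it is within distance $L^j$ of some $x_i$. By locality, a small set that is not near carries the bulk activity. This also holds on the torus, because its $L^j$-neighbourhood embeds in $\Z^2$.

Call the step from $j$ to $j+1$ \emph{regular} in each of the following cases.
\begin{itemize}
\item Either $I\le1$ or $L^{j+1}\le R/10$. Then $U_{j+1}(\bff_i)\le C\beta_0^{-1}\log L\le\frac15$, distinct charges do not interact, and at most $|X|_j$ of them are within distance $L^{j+1}/10$ of $X^+$.
\item $I\ge2$ and $L^j\ge C_1I\varrho R$, with $C_1$ large. By neutrality, $\bff=(d^*\alpha,d\mu)$ with $\|\alpha\|_1+\|\mu\|_1\le CI\varrho R$. Hence $U_{j+1}(\bff)\le C(I\varrho RL^{-j})^2\le\frac15$.
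\end{itemize}
In both cases the loss is $\Xi=1$, and each $(j+1)$-block meets at most $C$ near small sets. It meets at most $CL^2$ other small sets. Parts (i) and (ii) of Proposition~\ref{prop:step} therefore give
\begin{equation}\label{eq:rec}
a_{j+1}\le CL^{-1}a_j+A^4a_j^2+CL\epsilon_j .
\end{equation}
Since $a_1\le C_L\epsilon$, induction gives $a_j\le C_L\epsilon L^{-j/2}$ as long as the steps are of the first type. This settles the case $I\le1$.

If $I\ge2$, there are at most $C'$ irregular steps, each with loss at most $C'$. At the first of them $a_j\le C'R^{-1/2}$. For large $R$, Proposition~\ref{prop:step} applies to each of them and gives $a_{j+1}\le C'a_j$. After these steps $a_j$ is still as small as we wish, and \eqref{eq:rec} propagates the bound $a_j\le C'L^{-j/2}$. The bound on $\delta_B^\bff$ follows from Proposition~\ref{prop:step}.
\end{proof}

For $j\ge2$, define the \emph{local energy} of the observable on $\Z^2$ by
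\begin{equation}\label{eq:ke}
\ke_j(\bff)=\sum_{B}\log\frac{1+\delta_B^0}{1+\delta_B^\bff},
\end{equation}
where $B$ runs over the $j$-blocks. Only near blocks contribute, so
\begin{equation}\label{eq:kebound}
|\ke_j(\bff)|\le C'L^{-j/2}.
\end{equation}

\section{Final integral}

\begin{proposition}\label{prop:final}
Let $k$ and $\ell$ be fixed and finitely supported, and let their external charge $\bff$ satisfy Assumption~\ref{ass}. Suppose either that $\ell=\tau=0$, or that $k=0$ and $\tau$ is any twist. Then
\[
\lim_{M\to\infty}\frac{Z_\beta(k,\ell+\tau)}{Z_\beta(0,\tau)}=\exp\Big(-\frac12\sum_{j\ge1}U_j(\bff)+\sum_{j\ge2}\ke_j(\bff)\Big).
\]
\end{proposition}

\begin{proof}
Twists are closed, so they change neither $\bff$ nor the activities. Apply \eqref{eq:Z1} and \eqref{eq:step} to the numerator and the denominator, up to the scale $J=M-1$. By locality, the numbers $\delta_B$ are those of $\Z^2$. This gives the stated expression, with the sums restricted to $j\le J$, multiplied by $Z_J(K_J^\bff)/Z_J(K_J^0)$.

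There are $2^{L^2}$ polymers at scale $J$. By Lemma~\ref{lem:cJ} and Proposition~\ref{prop:obs}, the nonempty ones contribute $O(L^{-J/2})$ to each $Z_J$. The empty polymer contributes $\cJ_J(0;1)$, a sum over the classes of closed integer forms $m$. We show that it converges to
\[
\Theta_\tau=\sum_{h\in\sg(\Z^2+(\tau_1,\tau_2)/N)}e^{-|h|^2/2}>0
\]
for both the numerator and the denominator.

Write $\bff=(\nu,v)$, and let $h$ be the projection of $\mu$ onto the constant forms. Then
\[
(\nu,\rho_J\Delta^{-1}\nu)+(\mu,\rho_J\Pi\mu)=|h|^2+(\nu,\rho_J\Delta^{-1}\nu)+(v,\rho_J\Delta^{-1}v).
\]
The last two terms are $O(L^{-2M})$, because $\nu$ and $v$ are fixed and have zero sum. The contribution of $\ell$ to $h$ tends to zero. If $k=0$, there is no phase. If $\ell=\tau=0$, write $\nu=d^*\alpha$ with $N\alpha/\se$ a fixed integer form. Since $\mu$ is closed, $(\nu,\Delta^{-1}d^*\mu)=(\alpha,\mu)-(\alpha,h)$. The first term lies in $2\pi\Z$ and the second is $O(L^{-M}|h|)$. Dominated convergence completes the proof.
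\end{proof}

\section*{Part II. Asymptotics of the Correlation Functions}
\addcontentsline{toc}{section}{Part II. Asymptotics of the Correlation Functions}

\section{Coulomb energy and local energy}

We use the standard asymptotics of the potential kernel of $\Z^2$ \cite[Theorem~4.4.4]{LL}. For a constant $c_0$,
\[
\mathfrak a(x)=\int_{[-\pi,\pi]^2}\frac{1-\cos\xi\cdot x}{\lambda(\xi)}\frac{d\xi}{(2\pi)^2}=\frac1{2\pi}\log|x|+c_0+O(|x|^{-2}).
\]
Let $\bff$ be purely electric or purely magnetic, with charges $f_i$ of zero sum at the points $x_i$. Since $\sum_j\Gamma_j=1/\lambda$ for $\lambda>0$, and $\sum_{i<i'}f_if_{i'}=-\frac12\sum_if_i^2$,
\begin{equation}\label{eq:coulomb}
-\frac12\sum_{j\ge1}U_j(\bff)=\sum_{i<i'}f_if_{i'}\,\mathfrak a(x_i-x_{i'})=\sum_{i<i'}\frac{f_if_{i'}}{2\pi}\log|x_i-x_{i'}|-\frac{c_0}2\sum_if_i^2+O(R^{-2}).
\end{equation}

For an integer $k$ with $1\le|k|\le\sqrt{\beta/\beta_0}$, let $E_k(x)=\sum_j\ke_j(\bff)$, where $\bff$ is the single electric charge $k/\sqrt{\betaeff}$ at $x$. By \eqref{eq:kebound}, $E_k$ is bounded. The second symmetry gives $E_{-k}=E_k$, and the third then shows that $E_k$ is real. Because of the block structure, $E_k$ could depend on $x$. The next result shows that it does not.

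\begin{corollary}\label{cor:neutral}
There are constants $c_k>0$ with the following property. Let $1\le|k_i|\le\sqrt{\beta/\beta_0}$ and $\sum_ik_i=0$, and let the distances between $x_1,\dots,x_I$ lie in $[R,\varrho R]$. Then, as $R\to\infty$,
\[
\Big\langle\prod_ie^{ik_i\theta_{x_i}}\Big\rangle_\beta=\prod_ic_{|k_i|}\prod_{i<i'}|x_i-x_{i'}|^{\frac{k_ik_{i'}}{2\pi\betaeff}}\big(1+O_{I,\varrho}(R^{-1/2})\big).
\]
\end{corollary}

\begin{proof}
The charges are $f_i=k_i/\sqrt{\betaeff}$, so Assumption~\ref{ass} holds. If $L^j\le R/10$, each $j$-block is near at most one $x_i$. By locality, $\ke_j(\bff)=\sum_i\ke_j(\bff_i)$ for these scales. By \eqref{eq:kebound}, the remaining scales contribute $O(R^{-1/2})$. Proposition~\ref{prop:final} therefore gives
\begin{equation}\label{eq:pre}
\log\Big\langle\prod_ie^{ik_i\theta_{x_i}}\Big\rangle_\beta=-\frac12\sum_{j\ge1}U_j(\bff)+\sum_iE_{k_i}(x_i)+O(R^{-1/2}).
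\end{equation}
Apply this to charges $k,-k$ at $x,y$, and then at $x+z,y+z$. The left side and the Coulomb energy are translation invariant. Hence
\[
E_k(x+z)-E_k(x)=\lim_{|y|\to\infty}\big(E_k(y)-E_k(y+z)\big),
\]
and the right side does not depend on $x$. Thus $E_k$ is affine. Being bounded, it is constant. The claim follows from \eqref{eq:coulomb} and \eqref{eq:pre}, with $c_k=\exp(E_k-c_0k^2/2\betaeff)$.
\end{proof}

\section{Duality and the emergent symmetry}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Formula \eqref{eq:main} is the case $I=2$ of Corollary~\ref{cor:neutral}. The estimate on $\betaeff=\beta/(1-s)$ follows from $|s|\le\epsilon$.

To prove \eqref{eq:dualrel}, let $\ell$ be the line defect along a path from $x$ to $y$, as in Lemma~\ref{lem:KW}. At inverse temperature $\beta$, it carries two opposite magnetic charges of modulus $\sg/N\le2\beta_0^{-1/2}$. By Proposition~\ref{prop:final}, the ratio $Z_\beta(0,\ell+\tau)/Z_\beta(0,\tau)$ has a limit that does not depend on $\tau$. By Lemma~\ref{lem:KW} with $\beta$ and $\beta^*$ exchanged, this limit equals $\langle e^{i(\theta_x-\theta_y)}\rangle_{\beta^*}$. By \eqref{eq:kebound} and \eqref{eq:coulomb}, it lies between two positive multiples of
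\[
|x-y|^{-\frac{\sg^2}{2\pi N^2}}=|x-y|^{-\frac{2\pi\betaeff(\beta)}{N^2}} .
\]
The hypothesis of the theorem is symmetric in $\beta$ and $\beta^*$, so \eqref{eq:main} also holds at $\beta^*$. Comparing exponents gives $2\pi\betaeff(\beta)/N^2=1/(2\pi\betaeff(\beta^*))$, which is \eqref{eq:dualrel}. If $\beta=\beta^*=N/2\pi$, it follows that $\betaeff=N/2\pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:multi}]
If $\sum_ik_i=0$, the statement follows from Corollary~\ref{cor:neutral}. Suppose that $\sum_ik_i\ne0$, and let $\sigma$ be the reflection of the first coordinate.

The torus has odd side, so $\sigma$ fixes one column of sites and bisects one column of edges. The edge weight has nonnegative Fourier coefficients on $\Z_N$. Expand it on the bisected edges and condition on the fixed column. This shows that $(F,F')\mapsto\langle F\,\overline{F'\circ\sigma}\rangle$ is a positive semidefinite form on functions of the spins in one half of the torus. By Cauchy--Schwarz with $F'=1$, and passing to the limit,
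\[
|\langle F\rangle_\beta|^2\le\langle F\,\overline{F\circ\sigma}\rangle_\beta
\]
for every local function $F$ of the spins in the right half-plane.

Take for $F$ the observable of the theorem, translated by $KRe_1$ up to rounding, with $K$ large and fixed. The observable on the right has total charge zero. By Corollary~\ref{cor:neutral},
\[
\limsup_{R\to\infty}R^{\frac{\sum_ik_i^2}{2\pi\betaeff}}|\langle F\rangle_\beta|^2\le C''\prod_{i,i'}\big|y_i-\sigma y_{i'}+2Ke_1\big|^{-\frac{k_ik_{i'}}{2\pi\betaeff}},
\]
where $C''$ does not depend on $K$. By translation invariance, neither does the left side. As $K\to\infty$, the product is asymptotic to $(2K)^{-(\sum_ik_i)^2/2\pi\betaeff}$, which tends to zero.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABKM} S.~Adams, S.~Buchholz, R.~Koteck\'y and S.~M\"uller. Cauchy--Born rule from microscopic models with non-convex potentials. arXiv:1910.13564, 2019.

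\bibitem{Bau} R.~Bauerschmidt. A simple method for finite range decomposition of quadratic forms and Gaussian fields. \emph{Probab. Theory Related Fields}, 157:817--845, 2013.

\bibitem{BPR1} R.~Bauerschmidt, J.~Park and P.-F.~Rodriguez. The Discrete Gaussian model, I. Renormalisation group flow at high temperature. \emph{Ann. Probab.}, 52:1253--1359, 2024.

\bibitem{BPR2} R.~Bauerschmidt, J.~Park and P.-F.~Rodriguez. The Discrete Gaussian model, II. Infinite-volume scaling limit at high temperature. \emph{Ann. Probab.}, 52:1360--1398, 2024.

\bibitem{Bry} D.~C.~Brydges. Lectures on the renormalisation group. In \emph{Statistical Mechanics}, IAS/Park City Math. Ser. 16, pages 7--93. Amer. Math. Soc., 2009.

\bibitem{BY} D.~Brydges and H.-T.~Yau. Grad $\phi$ perturbations of massless Gaussian fields. \emph{Commun. Math. Phys.}, 129:351--392, 1990.

\bibitem{Car} J.~L.~Cardy. General discrete planar models in two dimensions: duality properties and phase diagrams. \emph{J. Phys. A}, 13:1507--1515, 1980.

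\bibitem{DH} J.~Dimock and T.~R.~Hurd. Sine-Gordon revisited. \emph{Ann. Henri Poincar\'e}, 1:499--541, 2000.

\bibitem{EPS} S.~Elitzur, R.~B.~Pearson and J.~Shigemitsu. Phase structure of discrete Abelian spin and gauge systems. \emph{Phys. Rev. D}, 19:3698--3714, 1979.

\bibitem{Fal1} P.~Falco. Kosterlitz--Thouless transition line for the two dimensional Coulomb gas. \emph{Commun. Math. Phys.}, 312:559--609, 2012.

\bibitem{Fal2} P.~Falco. Critical exponents of the two dimensional Coulomb gas at the Berezinskii--Kosterlitz--Thouless transition. arXiv:1311.2237, 2013.

\bibitem{FS} J.~Fr\"ohlich and T.~Spencer. The Kosterlitz--Thouless transition in two-dimensional abelian spin systems and the Coulomb gas. \emph{Commun. Math. Phys.}, 81:527--602, 1981.

\bibitem{JKKN} J.~V.~Jos\'e, L.~P.~Kadanoff, S.~Kirkpatrick and D.~R.~Nelson. Renormalization, vortices, and symmetry-breaking perturbations in the two-dimensional planar model. \emph{Phys. Rev. B}, 16:1217--1241, 1977.

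\bibitem{Kad} L.~P.~Kadanoff. Lattice Coulomb gas representations of two-dimensional problems. \emph{J. Phys. A}, 11:1399--1417, 1978.

\bibitem{LL} G.~F.~Lawler and V.~Limic. \emph{Random Walk: A Modern Introduction}. Cambridge University Press, 2010.

\bibitem{OAI} OpenAI. BKT universality for height and planar spin fields. Preprint, September 2026.

\bibitem{Park} J.~Park. Central limit theorem for multi-point functions of the 2D Discrete Gaussian model at high temperature. \emph{Commun. Math. Phys.}, 406:234, 2025.

\bibitem{PW} J.~Park and W.~Wu. Two dimensional Villain model in the BKT phase. arXiv:2610.10083, 2026.

\end{thebibliography}

\end{document}
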